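\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,amscd}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{ex}{Example}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\p}{\mathfrak{p}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}

\title{Hirzebruch classes and motivic Chern classes\\
of point counting functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Hirzebruch class transformation $T_y$ and the motivic Chern
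class transformation $mC_*$ of Brasselet, Sch\"urmann and Yokura are defined on
a group of integer valued functions, like the Chern class transformation of
MacPherson. Over any field of characteristic zero, the classes of a morphism
$f:Y\to X$ depend only on the numbers of points of its fibres over finite
fields. If $Y$ is smooth and $f$ is proper, these numbers even determine the
complexes $Rf_*\Omega^j_Y$ up to isomorphism. This gives a refinement of $mC_*$
which lifts the whole Hodge polynomial, and we determine all quotient theories
of $K_0(var/X)$ on which the refinement exists. Over a number field, a set of
primes of upper density one and an estimate in mean square suffice; both the
density and the constant in the estimate are optimal. The proofs rest on a
positivity property of squares in the Grothendieck ring of real mixed Hodge
modules. Finally we extend $T_y$ to a larger group of functions, which contains
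the trace function of the intersection complex.
\end{abstract}

\section*{Introduction}

Let $X$ be an algebraic variety over a field $k$ of characteristic zero. This
paper concerns the motivic Chern class transformation $mC_*$ and the Hirzebruch
class transformation $T_y$. Brasselet, Sch\"urmann and Yokura constructed them
on the relative Grothendieck group $K_0(var/X)$, first for $k\subset\C$
\cite{BSY1} and then in general \cite{BSY2}. At $y=-1$ the Hirzebruch class of
$f:Y\to X$ depends only on a function on $X$, the Euler characteristic of the
fibres, by the theorem of MacPherson \cite{M}. We prove a statement of this
kind for all $y$. The function to be used is
\[x\longmapsto \#f^{-1}(x)(\F_q),\]
where $x$ runs through the points over finite fields of a model of $X$.

Let $C(X)$ be the group generated by these counting functions, with pushdown
given by summation along fibres. Let $G^{\oplus}(X)$ be the Grothendieck group
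of $D^b_{coh}(X)$ with respect to direct sums only. We construct the middle
vertical map in the commutative diagram
\[\begin{CD}
K_0(var/X) @>N>> C(X) @= C(X)\\
@V{mC_*}VV @VV{hC_*}V @VV{T_y}V\\
G_0(X)[y] @<<< G^{\oplus}(X)[y] @>{td_{(1+y)}}>>
H_*(X)\otimes\Q[y,(1+y)^{-1}].
\end{CD}\]
The counting map $N$ is onto and in general not injective. So the existence
theorems of \cite{BSY1,BSY2} are strengthened on both sides: the domain is
replaced by a quotient, and the range by a finer group. The transformations on
$C(X)$ are characterized by their compatibility with proper pushdown and their
values for smooth $X$:
\begin{itemize}
\item $hC_*(1_X)=\sum_j[\Omega^j_X]\,y^j$ in $G^{\oplus}(X)[y]$;
\item $mC_*(1_X)=\sum_j[\Omega^j_X]\,y^j$ in $G_0(X)[y]$;
\item $T_y(1_X)=\widetilde{td_{(y)}}(TX)\cap[X]$.
\end{itemize}

We also determine how much information these classes need.
\begin{itemize}
\item The transformation $hC_*$ exists on a quotient theory of $K_0(var/-)$
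if and only if the Hodge polynomial exists on its value at a point
(Theorem \ref{thm:hC}).
\item Over a number field it suffices to count over the residue fields of a
set of primes of upper density one. No smaller density is enough
(Theorem \ref{thm:sharp} and Example \ref{ex:density}).
\item Let $Y$ and $Y'$ be smooth $n$-folds, proper over $X$. Then equality of
the counts can be weakened to
\[\sum_{x\in X(\F_q)}\bigl(\#Y_x(\F_q)-\#Y'_x(\F_q)\bigr)^2\le c\,q^n
\qquad\text{for large $q$},\]
with any constant $c<1$. This fails for $c=1$ (Theorem \ref{thm:sharp} and
Example \ref{ex:constant}).
\end{itemize}

For $X$ a point, the fact that point counts determine Hodge numbers is due to
Ito \cite{It}, Wang \cite{Wa} and Katz \cite{Ka1}, and we use it as an input.
In that case the use of duality to allow an error term goes back to van den
Bogaart and Edixhoven \cite{BE}. For general $X$, the theorem of Katz gives the
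Hodge polynomials of the fibres, but these do not determine $T_y$
(Example \ref{ex:fibres}). The Chebotarev theorem gives the perverse sheaves
which occur in $Rf_!\Q_\ell$, but not their Hodge filtrations. The filtrations
are needed in order to apply the transformation on mixed Hodge modules of
\cite{BSY1,BSY2,Sch}.

Our method is to pass to the fibre square. The class of
$\alpha\in K_0(var/X)$ in the Grothendieck group of real mixed Hodge modules
vanishes as soon as a single polynomial does, namely the Hodge polynomial of
$\alpha^2$. This is a Hodge theoretic counterpart of the orthogonality
relations for $\ell$-adic trace functions \cite[Chapter 1]{Ka2}, from which the
idea is taken. Relative $p$-adic Hodge theory, as in \cite{LZ}, is not needed.

In the last section the same argument is applied to the trace functions of
perverse Nori motives, so that the intersection Hirzebruch class also becomes
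the class of a function. One natural strengthening is not proved here: that
point counts determine the class of the mixed Hodge module with its
\emph{rational} structure. We show that this holds for all $X$ if it holds for
a point (Corollary \ref{cor:mH}), where it is predicted by the Tate conjecture.

\section{Hodge numbers and point counts}

A variety is a reduced separated scheme of finite type over $k$, and
$pt=\Spec k$. Smooth varieties may be empty or have components of different
dimensions. By resolution of singularities, each element of $K_0(var/X)$ can be
written as
\begin{equation}\label{eq:diff}
[Y\to X]-[Y'\to X],\qquad\text{$Y,Y'$ smooth and proper over $X$.}
\end{equation}
For $X=pt$ one can take $Y$ and $Y'$ projective.

The Hodge characteristic is the ring homomorphism
$Hc:K_0(var/pt)\to\Z[u,v]$ with
\[Hc(W)=\sum_{i,j}\dim_k H^i(W,\Omega^j_W)\,u^jv^i\]
for $W$ smooth and complete. It exists by mixed Hodge theory if $k\subset\C$,
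and in general by descent to finitely generated subfields. It does not change
under extension of $k$. Its value at $(u,v)=(y,-1)$ is the Hirzebruch genus
$\chi_y$.

Suppose that $k$ is a number field. For a prime $\p$ of $k$, let $q_\p$ be the
order of the residue field and $\F_{\p,r}$ its extension of degree $r$. For
$\gamma\in K_0(var/pt)$ we denote by $N_\gamma(\p,r)$ the virtual number of
$\F_{\p,r}$-points of the reduction of $\gamma$. It is well defined outside a
finite set of primes, which we always discard. Density means natural density.
The following is the argument of \cite{It,Wa,Ka1}, in the form that we need.

\begin{prop}\label{prop:point}
Let $k$ be a number field, $\Sigma$ a set of primes of upper density one, and
$\gamma\in K_0(var/pt)$.
\begin{enumerate}
\item If $N_\gamma(\p,1)=0$ for all $\p\in\Sigma$, then $Hc(\gamma)=0$.
\item Let $n\ge0$. If
$\limsup_{r\to\infty}|N_\gamma(\p,r)|/q_\p^{rn}<1$ for all $\p\in\Sigma$, then
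$Hc(\gamma)$ has no term of total degree $\ge 2n$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $\gamma=[W]-[W']$ with $W,W'$ smooth and projective. Fix a prime $\ell$,
and for $g\in\mathrm{Gal}(\bar k/k)$ put
\[t_i(g)=\tr\bigl(g\mid H^i(W_{\bar k},\Q_\ell)\bigr)
-\tr\bigl(g\mid H^i(W'_{\bar k},\Q_\ell)\bigr).\]
The set $\Sigma$ meets every set of primes of positive density. So by the
Chebotarev theorem, the conjugates of the geometric Frobenius elements $F_\p$
with $\p\in\Sigma$ are dense in the image of the Galois group.

We begin with 2. For $\p\in\Sigma$ the trace formula gives
\[N_\gamma(\p,r)=\sum_i(-1)^it_i(F_\p^r)=\sum_\lambda c_\lambda\lambda^r,\]
with distinct Frobenius eigenvalues $\lambda$, regarded as complex numbers, and
nonzero integers $c_\lambda$. If the last sum is not empty, let $\rho$ be the
largest $|\lambda|$. Then
\[\lim_{s\to\infty}\frac1s\sum_{r=1}^{s}\frac{|N_\gamma(\p,r)|^2}{\rho^{2r}}
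=\sum_{|\lambda|=\rho}c_\lambda^2\ge1,\]
so the hypothesis forces $\rho<q_\p^n$. The eigenvalues on $H^i$ have absolute
value $q_\p^{i/2}$ \cite{De}, and hence cannot cancel against those of another
degree. Thus $t_i(F_\p)=0$ for $i\ge2n$, and $t_i=0$ by density. For these $i$
the two Galois representations have the same semisimplification, and so the
same Hodge--Tate weights at a place above $\ell$. By Faltings \cite{Fa}, the
multiplicities of these weights are the Hodge numbers of total degree $i$.

In case 1, density gives $\sum_i(-1)^it_i=0$. Hence $N_\gamma(\p,r)=0$ for all
$r$, and 2 applies with $n=0$.
\end{proof}

\begin{cor}[Katz \cite{Ka1}]\label{cor:katz}
Let $k$ be any field of characteristic zero. Suppose that
$\gamma\in K_0(var/pt)$ is defined over a finitely generated subring
$R\subset k$, and that its virtual number of points is zero for every
homomorphism from $R$ to a finite field. Then $Hc(\gamma)=0$.
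\end{cor}

\begin{proof}
After enlarging $R$, the class $\gamma$ is a difference of two smooth
projective $R$-schemes whose Hodge cohomology is free and commutes with base
change. Specialize along a homomorphism from $R$ to a number field and apply
Proposition \ref{prop:point}.
\end{proof}

\section{Hirzebruch classes of counting functions}

A \emph{model} of $X$ is a separated scheme $\mathcal X$ of finite type over a
finitely generated subring $R\subset k$, with $\mathcal X\otimes_Rk=X$.
Consider the integer valued functions on the set of all morphisms
$x:\Spec\F_q\to\mathcal X$, for all $q$. We identify two such functions if they
agree after enlarging $R$. Any two models of a variety, or of a morphism,
become isomorphic after enlarging $R$. So we obtain a ring $Fun(X)$, and for
$f:X'\to X$ the operations
\[f^*\varphi=\varphi\circ f,\qquad
(f_!\varphi)(x)=\sum_{x'\in\mathcal X'(\F_q),\ f(x')=x}\varphi(x').\]
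The group $K_0(var/X)$ is a ring under fibre product, and
\[N:K_0(var/X)\to Fun(X),\qquad N[f:Y\to X]=f_!1_Y,\]
is a ring homomorphism which commutes with $f^*$ and $f_!$. Its image $C(X)$ is
the group of \emph{counting functions}.

Let $H_*(X)$ denote Chow groups or, if $k=\C$, even Borel--Moore homology. Let
$\widetilde{td_{(y)}}$ be the multiplicative class belonging to the power
series $z(1+y)/(1-e^{-z(1+y)})-zy$.

\begin{thm}\label{thm:main}
Over every field $k$ of characteristic zero there are unique homomorphisms
\[mC_*:C(X)\to G_0(X)[y]\qquad\text{and}\qquad
T_y:C(X)\to H_*(X)\otimes\Q[y]\]
which commute with proper pushdown and satisfy
\[mC_*(1_X)=\sum_j[\Omega^j_X]\,y^j,\qquad
T_y(1_X)=\widetilde{td_{(y)}}(TX)\cap[X]\]
whenever $X$ is smooth.
\end{thm}

Their compositions with $N$ are the transformations of \cite{BSY1,BSY2}, which
we denote by the same symbols. The formulae proved there for exterior products
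and smooth pullback pass to $C(X)$, since $N$ is onto and respects these
operations.

\begin{thm}\label{thm:sharp}
Let $k$ be a number field and $\Sigma$ a set of primes of upper density one.
\begin{enumerate}
\item Let $\alpha\in K_0(var/X)$. If $N\alpha$ vanishes on
$\mathcal X(\F_{\p,1})$ for all $\p\in\Sigma$, then $mC_*(\alpha)=0$ and
$T_y(\alpha)=0$.
\item Let $f:Y\to X$ and $f':Y'\to X$ be proper, with $Y$ and $Y'$ smooth of
pure dimension $n$. Suppose that for all $\p\in\Sigma$
\begin{equation}\label{eq:gap}
\limsup_{r\to\infty}\ q_\p^{-rn}\sum_{x\in\mathcal X(\F_{\p,r})}
\bigl(f_!1_Y(x)-f'_!1_{Y'}(x)\bigr)^2<1.
\end{equation}
Then $Rf_*\Omega^j_Y\simeq Rf'_*\Omega^j_{Y'}$ for all $j$. In particular
$[Y\to X]$ and $[Y'\to X]$ have the same images under $mC_*$ and $T_y$.
\end{enumerate}
\end{thm}

Here $\mathcal X(\F_{\p,r})$ means the points of the reduction at $\p$. Both
theorems are proved in the next section. We first show by examples that they
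say more than the statements on $K_0(var/X)$, and that their hypotheses cannot
be relaxed.

\begin{ex}
Let $E$ and $E'$ be isogenous, non-isomorphic complex elliptic curves. They
have the same counting function, but $[E]\ne[E']$ in $K_0(var/pt)$, as the
Albanese variety shows \cite{Po}. So $([E]-[E'])\cdot[id_X]$ is a nonzero
element of the kernel of $N$, for every nonempty complex variety $X$.
\end{ex}

\begin{ex}\label{ex:fibres}
Finite fields cannot be replaced by geometric points. Let $k=\C$, let
$s:\mathbb P^1\to\mathbb P^1$ be the map $z\mapsto z^2$, and put
\[\alpha=[s]-2[id_{\mathbb P^1}]+[\{0,\infty\}\to\mathbb P^1].\]
The fibre of $\alpha$ over every closed point is zero in $K_0(var/pt)$. But the
degree of $T_y(\alpha)$ is $(1-y)-2(1-y)+2=1+y$.
\end{ex}

\begin{ex}\label{ex:constant}
The constant in \eqref{eq:gap} is optimal for every $n$. For
$Y=X=\mathbb A^n$ and $Y'=\emptyset$ the sum of squares is exactly $q^n$, and
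the classes differ. For a less degenerate case, let $Y'=X$ be a smooth
projective surface and $Y$ its blow-up in a rational point. The sum is exactly
$q^2$, and $\chi_y(Y)-\chi_y(Y')=-y$.
\end{ex}

\begin{ex}\label{ex:density}
No density less than one suffices in Theorem \ref{thm:sharp}, even if all the
fields $\F_{\p,r}$ are used. Let $k=\Q$, let $l=2g+1$ be a prime with
$l\equiv1\pmod{2^s}$, and let $B$ be the smooth projective curve $w^2=z^l+1$,
of genus $g$. Put
\[h=[\mathbb P^1]-[B],\qquad
\gamma=h^2-2g\,[\mathbb A^1]\,[\Spec\Q(\zeta_l)].\]
Since $\chi_y(h)=g(1-y)$, we have
\[\chi_y(\gamma)=g^2(1-y)^2+4g^2y=g^2(1+y)^2\ne0.\]
Let $p\nmid2l$ have even order $2t$ modulo $l$. These primes have density at
least $1-2^{-s}$. We claim that the virtual number of $\F_q$-points of $\gamma$
is zero for every power $q$ of $p$.

If $q\not\equiv1\pmod l$, then $z\mapsto z^l$ is bijective on $\F_q$, so both
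terms of $\gamma$ count zero. Otherwise $q$ is a power of $b^2$, where $b=p^t$.
As $2l$ divides $b+1$, the Hermitian curve $w^{b+1}=z^{b+1}+1$ covers the
reduction of $B$. The Hermitian curve is maximal over $\F_{b^2}$, that is, all
its Frobenius eigenvalues on $H^1$ equal $-b$. The same then holds for $B$, and
both terms of $\gamma$ count $4g^2q$.

The class $\gamma$ is a difference of two smooth projective surfaces, because
$[\mathbb A^1]=[\mathbb P^1\times\mathbb P^1]-[\mathbb P^2]$. So the example
applies to both parts of the theorem. Its reduction modulo $p$ also shows that
Theorem \ref{thm:main} is false over the finite field $\F_p$.
\end{ex}

\section{Motivic Chern classes up to isomorphism}

Let $G^{\oplus}(X)$ be the abelian group generated by the isomorphism classes
of objects of $D^b_{coh}(X)$, subject to $[P\oplus P']=[P]+[P']$. It has proper
pushdown, flat pullback and exterior products, and it maps onto $G_0(X)$. The
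Poincar\'e polynomial $P\mapsto\sum_i\dim H^i(P)\,v^i$ identifies
$G^{\oplus}(pt)$ with $\Z[v,v^{-1}]$.

Write $\int_X$ for pushdown to a point. For $\alpha\in K_0(var/X)$ put
\[Q(\alpha):=Hc\Bigl(\int_X\alpha^2\Bigr)\in\Z[u,v].\]
If $\alpha=[Y\to X]-[Y'\to X]$, this is
\[Q(\alpha)=Hc(Y\times_XY)-2\,Hc(Y\times_XY')+Hc(Y'\times_XY').\]
All results of the previous section come from the following criterion, which is
proved in Section \ref{sec:hodge}.

\begin{thm}\label{thm:square}
Let $f:Y\to X$ and $f':Y'\to X$ be proper, with $Y$ and $Y'$ smooth, and let
$\alpha=[f]-[f']$. Assume one of the following.
\begin{enumerate}
\item $Q(\alpha)=0$.
\item $Y$ and $Y'$ have pure dimension $n$, and no monomial $(uv)^e$ with
$e\ge n$ occurs in $Q(\alpha)$.
\end{enumerate}
Then $Rf_*\Omega^j_Y\simeq Rf'_*\Omega^j_{Y'}$ in $D^b_{coh}(X)$ for all $j$.
\end{thm}

A \emph{system of relations} $I$ assigns to each $k$-variety $X$ an ideal
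$I(X)\subset K_0(var/X)$, in such a way that these ideals are preserved by
$f^*$ and $f_!$ for all morphisms $f$. Equivalently, the quotients inherit
products, pullback and pushdown. The kernels of $N$ form such a system.

\begin{thm}\label{thm:hC}
For a system of relations $I$ the following are equivalent.
\begin{enumerate}
\item $Hc$ vanishes on $I(pt)$.
\item There are homomorphisms
\[hC_*:K_0(var/X)/I(X)\to G^{\oplus}(X)[y]\]
which commute with proper pushdown and send $[id_X]$ to
$\sum_j[\Omega^j_X]\,y^j$ for smooth $X$.
\end{enumerate}
In this case $hC_*$ is unique, it commutes with exterior products and \'etale
pullback, and on a point it equals $Hc$ with $u=y$.
\end{thm}

\begin{proof}
If $hC_*$ exists, its value on an element written as in \eqref{eq:diff} must be
\begin{equation}\label{eq:def}
\sum_j\bigl([Rf_*\Omega^j_Y]-[Rf'_*\Omega^j_{Y'}]\bigr)\,y^j.
\end{equation}
This proves uniqueness. On a point \eqref{eq:def} is $Hc$, so 2 implies 1.

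Assume 1. Disjoint unions of varieties give direct sums of complexes. Hence
\eqref{eq:def} defines a homomorphism on the quotient, provided that it
vanishes whenever $\alpha=[f]-[f']$ lies in $I(X)$. For such an $\alpha$ we
have $\alpha^2\in I(X)$ and $\int_X\alpha^2\in I(pt)$. So $Q(\alpha)=0$, and
Theorem \ref{thm:square} gives the required vanishing.

The remaining properties are read off from \eqref{eq:def}. For pushdown one
composes derived direct images. For \'etale pullback one uses flat base change.
For exterior products one uses the K\"unneth formula and
$\Omega^j_{Y_1\times Y_2}=\bigoplus_{a+b=j}
\Omega^a_{Y_1}\boxtimes\Omega^b_{Y_2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Uniqueness follows from \eqref{eq:diff}. By Corollary \ref{cor:katz}, the
system $I=\ker N$ satisfies condition 1 of Theorem \ref{thm:hC}. This gives
$hC_*$ on $C(X)$, and we let $mC_*$ be its composition with
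$G^{\oplus}(X)\to G_0(X)$.

Put $T_y=td_{(1+y)}\circ mC_*$, where $td_{(1+y)}=\sum_i(1+y)^{-i}td_i$ and
$td_i$ is the $i$-dimensional part of the Todd transformation of Baum, Fulton
and MacPherson. This commutes with proper pushdown. By a lemma of Yokura
\cite[Lemma 3.1]{BSY1}, it sends $1_X$ to $\widetilde{td_{(y)}}(TX)\cap[X]$ for
smooth $X$. Its values are therefore polynomials in $y$, by \eqref{eq:diff}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
In both cases write $\alpha=[f]-[f']$ as in \eqref{eq:diff}, and put
$\gamma=\int_X\alpha^2$. Then
\[N_\gamma(\p,r)=\sum_{x\in\mathcal X(\F_{\p,r})}N\alpha(x)^2.\]
By Proposition \ref{prop:point}, the polynomial $Q(\alpha)=Hc(\gamma)$ is zero
in case 1, and has no term of degree $\ge2n$ in case 2. Now apply
Theorem \ref{thm:square}.
\end{proof}

\begin{rem}
By \cite[Example 4.1]{BSY1}, the Hodge characteristic has no lift to homology
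classes which commutes with proper pushdown and finite \'etale pullback. That
argument uses $\pi_*\pi^*=\deg\pi$ for a finite \'etale cover $\pi$, an
identity which fails in $G^{\oplus}$. For $I=0$ the existence of $hC_*$ over
$\C$ is a formal consequence of Saito's decomposition theorem. Over a point,
Grothendieck groups for direct sums are also used in \cite{ASS}.
\end{rem}

\begin{ex}
One cannot replace $Hc$ by $\chi_y$ in Theorem \ref{thm:hC}, even if one asks
only for $mC_*$. Let $k=\C$, and let $I(X)$ consist of those $\alpha$ with
$\chi_y(\int_X\alpha\beta)=0$ for all $\beta$. This is a system of relations by
the projection formula, and $\chi_y$ vanishes on $I(pt)$. Let $\pi:E'\to E$ be
a connected \'etale double cover of an elliptic curve. Then
$\alpha=[\pi]-2[id_E]$ lies in $I(E)$, since $\chi_y$ is multiplicative in
\'etale covers of smooth complete varieties. But
$\pi_*\mathcal O_{E'}=\mathcal O_E\oplus L$ with $L$ nontrivial, so
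$mC_*(\alpha)=(1+y)([L]-[\mathcal O_E])\ne0$.
\end{ex}

\section{Hodge theoretic proof of the fibre square criterion}
\label{sec:hodge}

We use Saito's algebraic mixed Hodge modules on complex varieties, with
coefficients in $A=\Q$ or $A=\R$. Only the following properties are needed. For
the first three see \cite[Section 5]{Sa1} and
\cite[Theorems 3.21, 3.27 and Section 4]{Sa2}; for the last see
\cite[Section 2.3]{Sa1} and \cite{Sa3}.

\begin{enumerate}
\item[MHM1:] The category $MHM(X,A)$ is abelian, its objects have finite
length, and it has a faithful exact functor to perverse sheaves. The bounded
derived categories carry functors $f^*,f_!,f^!,\otimes$ and a duality
$\mathbb D$, lifting those on sheaves. The usual adjunctions, base change and
projection formulae and localization triangles hold. On a point one gets the
graded polarizable mixed $A$-Hodge structures.

\item[MHM2:] Simple modules are pure. A pure module $M$ of weight $w$ is
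semisimple, and $\mathbb DM\simeq M(w)$. A complex is said to have weights
$\le w$ if its $i$-th cohomology module has weights $\le w+i$, and $f_!$
preserves this condition. Let $A^H_Y$ be the constant Hodge complex. If $Y$ is
smooth and $f:Y\to X$ is proper, then $M^i=H^i(f_!A^H_Y)$ is pure of weight
$i$, and
\[f_!A^H_Y\simeq\bigoplus_iM^i[-i].\]
If moreover $Y$ has pure dimension $n$, then
$\mathbb DM^i\simeq M^{2n-i}(n)$.

\item[MHM3:] Let $a:S\to pt$ be smooth and connected of dimension $d$. By a
\emph{variation} on $S$ we mean a polarizable variation of pure $A$-Hodge
structure with quasi-unipotent local monodromy at infinity. Variations are
semisimple. A variation $V$ of weight $w$ gives a complex $V^H$ such that
$V^H[d]$ is a pure module of weight $w+d$. The functor $V\mapsto V^H$ is fully
faithful and respects tensor products. Every pure module on $S$ is of the form
$V^H[d]$ on a dense open subset, where $V$ may be zero. Finally,
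$a^!A=A^H_S(d)[2d]$.

\item[MHM4:] There are triangulated functors
$gr^F_{-j}DR:D^bMHM(X,A)\to D^b_{coh}(X)$ which commute with proper pushdown
and send $A^H_X$ to $\Omega^j_X[-j]$ for smooth $X$.
\end{enumerate}

By MHM1 the group $K_0(MHM(X,A))$ is a ring, and it is free abelian on the
simple modules. The map
\[mH_A:K_0(var/X)\to K_0(MHM(X,A)),\qquad[f:Y\to X]\mapsto[f_!A^H_Y],\]
is a ring homomorphism which commutes with $f^*$ and $f_!$.

\begin{lem}\label{lem:positive}
Let $m\in K_0(MHM(X,A))$ be nonzero. There is an integer $e$ such that
\begin{enumerate}
\item every simple module occurring in $m$ has weight $\le e$;
\item the Tate structure $A(-e)$ occurs in $\int_Xm^2$ with positive
multiplicity.
\end{enumerate}
\end{lem}

\begin{proof}
By MHM3 and noetherian induction, $X$ has a finite partition into smooth
connected locally closed subvarieties $i_S:S\to X$ such that
\[i_S^*m=\sum_Vn_{S,V}\,[V^H].\]
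Here $V$ runs through finitely many pairwise non-isomorphic simple variations
on $S$, and the integers $n_{S,V}$ are nonzero. The localization triangles give
\[m=\sum_Si_{S!}\,i_S^*m,\qquad\int_Xm^2=\sum_S\int_S(i_S^*m)^2.\]
As $m\ne0$, at least one pair $(S,V)$ occurs. Let $e$ be the maximum of
$\dim S+w(V)$ over these pairs, where $w(V)$ is the weight of $V$.

The complex $i_{S!}V^H[\dim S]$ has weights $\le e$. It has no cohomology in
positive degrees, since extension by zero is right exact for the perverse
$t$-structure. So all its cohomology modules have weights $\le e$. This
proves 1.

Now let $a:S\to pt$ be a stratum of dimension $d$. Let $V,V'$ be two of the
variations on $S$, of weights $w,w'$. The group $H^i_c(S,V\otimes V')$ vanishes
for $i>2d$. For $i\le2d$ its weights are at most
\[i+w+w'\le2d+w+w'\le2e.\]
So $A(-e)$ can occur in it only if $i=2d$ and $w=w'=e-d$. In that case the part
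of weight $2e$ is a semisimple quotient of $H^{2d}_c(S,V\otimes V')$. The
multiplicity of $A(-e)$ is therefore the dimension of
\begin{align*}
\Hom\bigl(H^{2d}_c(S,V\otimes V'),A(-e)\bigr)
&=\Hom\bigl(a_!(V\otimes V')^H,A(-e)[-2d]\bigr)\\
&=\Hom\bigl((V\otimes V')^H,A^H_S(-w)\bigr)\\
&=\Hom\bigl(V,V'^{\vee}(-w)\bigr)\simeq\Hom(V,V').
\end{align*}
The first equality holds because there is no cohomology above degree $2d$. The
second is adjunction. In the last line the morphisms are morphisms of
variations, and we have used a polarization of $V'$. By Schur's lemma, the
multiplicity of $A(-e)$ in $\int_Xm^2$ is
\[\sum_{\dim S+w(V)=e}n_{S,V}^2\,\dim_A\End(V)>0.\qedhere\]
\end{proof}

The reason for using real coefficients is that, for $\gamma\in K_0(var/pt)$,
\begin{equation}\label{eq:mult}
\text{multiplicity of $\R(-e)$ in $mH_\R(\gamma)$}
=\text{coefficient of $(uv)^e$ in $Hc(\gamma)$.}
\end{equation}
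Indeed both sides are additive, and for a smooth projective variety both equal
$h^{e,e}$. In the same way $mH_\R(\gamma)$ determines all of $Hc(\gamma)$.
Together with Lemma \ref{lem:positive} this gives

\begin{cor}\label{cor:kernel}
Let $X$ be a complex variety and $\alpha\in K_0(var/X)$. Then
$mH_\R(\alpha)=0$ if and only if $Q(\alpha)=0$. \qed
\end{cor}

\begin{proof}[Proof of Theorem \ref{thm:square}]
The maps $f$ and $f'$ are defined over a finitely generated subfield of $k$.
The polynomial $Q(\alpha)$ does not depend on the field of definition, and the
conclusion is preserved by field extension. So we may assume $k\subset\C$.

Let $M^i$ and $M'^i$ be the cohomology modules of $f_!\R^H_Y$ and
$f'_!\R^H_{Y'}$ on $X_\C$. By MHM2, the part of weight $i$ of
$m=mH_\R(\alpha_\C)$ is $(-1)^i([M^i]-[M'^i])$. Since both modules are
semisimple, this part vanishes if and only if $M^i\simeq M'^i$.

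\emph{Step 1: condition 2 implies condition 1.}
Suppose that 2 holds and $m\ne0$. Let $e$ be as in Lemma \ref{lem:positive}.
By \eqref{eq:mult} the monomial $(uv)^e$ occurs in $Q(\alpha)$, so $e<n$. Hence
$M^i\simeq M'^i$ for all $i\ge n$. By MHM2 we have $M^{2n-i}\simeq M^i(i-n)$,
and likewise for $M'$. So $M^i\simeq M'^i$ for all $i$, which contradicts
$m\ne0$. Thus $m=0$, and $Q(\alpha)=0$.

\emph{Step 2: reduction to complete $X$ under condition 1.}
Choose a compactification $\iota:X\to\bar X$, with boundary $\partial X$. Choose
smooth compactifications $\bar Y$ and $\bar Y'$ which map to $\bar X$. Since
$f$ and $f'$ are proper, the preimages of $X$ are $Y$ and $Y'$. So
$\iota_!\alpha-[\bar Y]+[\bar Y']$ comes from $K_0(var/\partial X)$. Write it
as $[Z]-[Z']$, with $Z$ and $Z'$ smooth and proper over $\partial X$. Then
\[\iota_!\alpha=[\bar Y\sqcup Z\to\bar X]-[\bar Y'\sqcup Z'\to\bar X].\]
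We have $(\iota_!\alpha)^2=\iota_!(\alpha^2)$, so
$Q(\iota_!\alpha)=Q(\alpha)=0$. The assertion for this pair over $\bar X$
restricts to the assertion over $X$.

\emph{Step 3: the isomorphism over $\C$.}
We now assume that $X$ is complete and $Q(\alpha)=0$. Corollary
\ref{cor:kernel} gives $m=0$, so $M^i\simeq M'^i$ for all $i$. The
decomposition in MHM2 gives $f_!\R^H_Y\simeq f'_!\R^H_{Y'}$. By MHM4, the
complexes $P=Rf_*\Omega^j_Y$ and $P'=Rf'_*\Omega^j_{Y'}$ become isomorphic on
$X_\C$.

\emph{Step 4: descent to $k$.}
This is the Noether--Deuring argument. As $X$ is complete, the groups of
morphisms in $D^b_{coh}(X)$ are finite dimensional over $k$, and they commute
with extension of $k$. A morphism $\phi:P\to P'$ is invertible if and only if
the two maps
\[\Hom(P',P)\to\End(P')\qquad\text{and}\qquad\Hom(P',P)\to\End(P)\]
given by composition with $\phi$ are surjective. This defines a Zariski open
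subset of the affine space $\Hom(P,P')$ over $k$. It has a complex point by
Step 3. Since $k$ is infinite, it has a $k$-point.
\end{proof}

\begin{cor}\label{cor:mH}
Let $k=\C$. The map $mH_\R$ factors through $C(X)$ for every $X$. The map
$mH_\Q$ factors through $C(X)$ for every $X$ if and only if it does so for
$X=pt$.
\end{cor}

\begin{proof}
If $N\alpha=0$, then $N(\int_X\alpha^2)=0$. For $A=\R$ apply Corollaries
\ref{cor:katz} and \ref{cor:kernel}. For $A=\Q$, the statement for a point
gives $\int_XmH_\Q(\alpha)^2=0$, and Lemma \ref{lem:positive} gives
$mH_\Q(\alpha)=0$.
\end{proof}

\begin{rem}
For a point, the rational statement says that smooth projective varieties with
the same counting function have isomorphic rational Hodge structures. It
follows from the Tate conjecture together with the semisimplicity of the Galois
action. We do not prove it, and none of our other results depends on it.
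\end{rem}

Since $mH_\R$ retains the monodromy, one also recovers local invariants.

\begin{cor}
Let $Y,Y'$ be smooth of pure dimension $n$ over $\Q$. Let
$f:Y\to\mathbb A^1$ and $f':Y'\to\mathbb A^1$ be proper, with finitely many
critical points. Suppose that
\[\sum_{z\in Y(\F_p)}e^{2\pi if(z)/p}=\sum_{z\in Y'(\F_p)}e^{2\pi if'(z)/p}\]
for a set of primes $p$ of upper density one. Then for each $c\in\C$, the sum
of the Hodge spectra of the critical points over $c$ is the same for $f$ and
$f'$.
\end{cor}

\begin{proof}
Let $\alpha=[f]-[f']$, and let $\alpha_0$ be its fibre at $0$. Up to scaling,
the only rational linear relation among the $p$-th roots of unity is that their
sum is zero. So $N\alpha$ is constant on $\mathbb A^1(\F_p)$ for the given
primes. Hence the counting function of
$\beta=\alpha-\alpha_0\cdot[id_{\mathbb A^1}]$ vanishes there. Proposition
\ref{prop:point} and Corollary \ref{cor:kernel} give $mH_\R(\beta_\C)=0$.

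Now apply Saito's vanishing cycle functor at $c$, together with the semisimple
part of the monodromy. It is exact, it kills constant modules, and it commutes
with proper pushdown \cite{Sa2}. So the direct sums of the reduced Milnor
cohomology groups over $c$ have the same class as real mixed Hodge structures
with an automorphism of finite order. This class determines the sum of the
spectra.
\end{proof}

\section{Hirzebruch classes of trace functions}

We now enlarge $C(X)$ so that it contains a function belonging to the
intersection complex. In this section $k\subset\C$ is a number field, $\ell$ is
a fixed prime, and varieties are quasi-projective. Let $K^{Nori}(X)$ be the
Grothendieck group of the perverse Nori motives of Ivorra and Morel. We use the
following results.

\begin{enumerate}
\item[NM1:] The group $K^{Nori}(X)$ is a commutative ring, with operations
$f^*$ and $f_!$. It has a Hodge realization in $K_0(MHM(X_\C,\Q))$. It also has
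an $\ell$-adic realization in the Grothendieck ring of those constructible
$\Q_\ell$-sheaves on $X$ which extend to a model. Both are ring homomorphisms
which commute with $f^*$ and $f_!$. For $X$ of pure dimension there is a class
whose two realizations are the intersection complexes \cite{IM,Te,Tu}. We shift
these so that they extend the constant sheaf on the smooth locus.

\item[NM2:] The group $K^{Nori}(pt)$ is generated by pure Nori motives. These
are direct summands of motives $H^i(W)(j)$ with $W$ smooth and projective
\cite{IM,HM}. The $\ell$-adic realization of a pure motive is Hodge--Tate at
the places above $\ell$, and the multiplicities of its Hodge--Tate weights are
the Hodge numbers of the Hodge realization \cite[Section 4]{DN}.
\end{enumerate}

Frobenius traces on stalks attach to $\xi\in K^{Nori}(X)$ a $\Q_\ell$-valued
function $\tr\xi$ on the points of a model, well defined after enlarging $R$.
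The map $\tr$ respects products and $f^*$, and it respects $f_!$ by
Grothendieck's trace formula. Let $\widetilde C(X)$ be its image. This group
contains $C(X)$. For $X$ of pure dimension it also contains the trace function
$ic_X$ of the intersection complex.

\begin{thm}
Let $m_\xi\in K_0(MHM(X_\C,\R))$ be the real Hodge realization of $\xi$. It
depends only on the function $\tr\xi$. Hence
\[mC_*(\tr\xi):=\sum_j\,[gr^F_{-j}DR(m_\xi)]\,(-y)^j
\qquad\text{and}\qquad T_y:=td_{(1+y)}\circ mC_*\]
are well defined on $\widetilde C(X)$, and they commute with proper pushdown.
On $C(X)$ they give the classes of Theorem \ref{thm:main}, pulled back to
$X_\C$. The class $T_y(ic_X)$ is the intersection Hirzebruch class
$IT_y(X_\C)$.
\end{thm}

\begin{proof}
Suppose that $\tr\xi=0$. Then $\gamma=\int_X\xi^2$ has trace zero at all powers
of $F_\p$, for almost all $\p$. By NM2 we can write
$\gamma=\sum_w([M_w]-[M'_w])$, with $M_w$ and $M'_w$ pure of weight $w$. Their
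Frobenius eigenvalues have absolute value $q_\p^{w/2}$ \cite{De}, so there is
no cancellation between different weights. Thus $M_w$ and $M'_w$ have the same
Frobenius traces. By the Chebotarev theorem their $\ell$-adic realizations have
the same semisimplification, and by NM2 they have the same Hodge numbers.

So every Tate structure $\R(-e)$ has multiplicity zero in
$\int_{X_\C}m_\xi^2$. Lemma \ref{lem:positive} gives $m_\xi=0$. The other
assertions follow from NM1 and MHM4, and from the definition of $IT_y$ as the
Hirzebruch class of the intersection Hodge complex \cite{BSY2,Sch}.
\end{proof}

\begin{rem}
For compact varieties of pure dimension, the recent preprint \cite{HL} proves
the conjecture of \cite{BSY2} that $IT_1$ is the $L$-class of Goresky and
MacPherson. Granting this, for projective $X$ of pure dimension we have
\[c_*(X_\C)=T_{-1}(1_X)\qquad\text{and}\qquad L_*(X_\C)=T_1(ic_X)\]
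in rational homology. Both classes are thus values of one transformation on
functions.
\end{rem}

\end{document}
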